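\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ig}{\operatorname{Ig}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
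\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}

\begin{document}
\title[Good reduction at primes dividing the level]{Good reduction of modular and Shimura curves at primes dividing the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Igusa, a modular curve has good reduction at each prime not dividing its level. We prove that the converse holds for all but finitely many congruence subgroups of $\SL_2(\Z)$, even for potentially good reduction, and that the largest prime at which it fails is $19$. We also treat Shimura curves, uniformly over all totally real fields, at primes where the quaternion algebra splits. There the converse fails in infinite families. In large genus, and at primes that are not ramified over $2$, the failures come from exactly two kinds of level structure: the normalizer of a non-split Cartan subgroup at a prime of norm $2^f\geq 4$, and an icosahedral subgroup at a prime of norm $9$.
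\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

Let $\Gamma\leq \SL_2(\Z)$ be a congruence subgroup of level $N$ containing $-1$. Igusa \cite{Igu59} showed that the modular curve $X_\Gamma$ has good reduction at every prime $p\nmid N$, and Morita \cite{Mor81} and Carayol \cite{Car86} proved the analogous statement for Shimura curves. It is natural to ask for the converse: must the curve degenerate at each prime dividing the level? The map to the $j$-line does degenerate there, but the curve itself could still have a smooth model, perhaps after an extension of the ground field.

For particular families, the answer can be read off from a semi-stable model. Such models are known for $X_0(p)$ \cite{DR73}, for $X_0(p^2)$ \cite{Edi90}, for $X_0(p^3)$ \cite{MC10}, for $X(p)$ \cite{BW04}, and for the curves attached to maximal subgroups in prime level \cite{EP21}. Weinstein \cite{Wei16} described them for full level $p^n$ with $p$ odd and with an auxiliary rigidifying level. It is also known that the converse cannot hold without exceptions.
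\begin{itemize}
\item The genus $3$ curve attached to the normalizer of a split Cartan subgroup of level $13$ has potentially good reduction at $13$. This is used in the determination of its rational points \cite{BDMTV}.
\item Padurariu--Park--Voight \cite{PPV26} list the finitely many full Atkin--Lehner quotients $X_0^D(N)^*$ of squarefree level that have good reduction at a prime dividing $DN$.
\end{itemize}
We know of no earlier result that covers arbitrary level structures. Our first theorem does so.

\begin{theorem}\label{theorem: modular}
There are only finitely many pairs $(\Gamma,p)$ such that
\begin{itemize}
\item $\Gamma\leq \SL_2(\Z)$ is a congruence subgroup containing $-1$,
\item $p$ is a prime dividing the level of $\Gamma$, and
\item $X_\Gamma$ has potentially good reduction at some place of $\overline{\Q}$ above $p$.
\end{itemize}
Every such pair has $p\leq 19$, and $p=19$ occurs.
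\end{theorem}

\begin{corollary}
Only finitely many curves $X_\Gamma$ have potentially good reduction everywhere. With finitely many exceptions, the isomorphism class of $X_\Gamma$ over $\overline{\Q}$ determines the set of primes dividing the level of $\Gamma$.
\end{corollary}

For Shimura curves the answer is different. Let $F\subset\R$ be a totally real field, and let $B$ be a quaternion algebra over $F$ that is split at the given real place and ramified at the others. Let $B^1$ be its group of elements of reduced norm $1$. A compact open subgroup $K\leq B^1(\A_f)$ containing $-1$ defines a connected curve $X(K)$ over $\overline{\Q}$, and we let $2\pi\chi(X(K))$ denote its hyperbolic area. Let $\p$ be a prime of $F$, of norm $q$, at which $B$ splits. We identify $B^1(F_\p)$ with $\SL_2(F_\p)$ in such a way that $K$ projects into $\SL_2(\cO_\p)$, and we put
\[ H\coloneqq K\cap \SL_2(\cO_\p). \]
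The level of $K$ is prime to $\p$ exactly when $H=\SL_2(\cO_\p)$. We do not assume that $K$ is a product of local groups.

\begin{theorem}\label{theorem: Shimura}
Consider the following conditions:
\begin{enumerate}
\item[(a)] $H=\SL_2(\cO_\p)$;
\item[(b)] $q\geq 4$ is even, and $H$ is the preimage of the normalizer of a non-split torus of $\SL_2(\F_q)$;
\item[(c)] $q=9$, and $H$ is the preimage of a subgroup of $\SL_2(\F_9)$ isomorphic to $\SL_2(\F_5)$.
\end{enumerate}
If one of them holds, then $X(K)$ has potentially good reduction at every place above $\p$.

Conversely, there is an absolute constant $\chi_0$ with the following property. If $\chi(X(K))>\chi_0$, if $\p^2\nmid 2$, and if $X(K)$ has potentially good reduction at some place above $\p$, then one of \textnormal{(a)}, \textnormal{(b)}, \textnormal{(c)} holds.
\end{theorem}

The constant $\chi_0$ does not depend on $F$, $B$ or $\p$, and only finitely many conjugacy classes of arithmetic Fuchsian groups have $\chi\leq\chi_0$ \cite{Bor81}. Since the level away from $\p$ is arbitrary, each of (b) and (c) gives infinitely many curves with potentially good reduction at a prime dividing the level. When $\p^2\mid 2$ we still obtain a necessary and sufficient condition, in the form of a numerical identity for $H$ (Theorem~\ref{theorem: general}), but we do not list its solutions.

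We now describe the proof. The quotient by $H$ of the Katz--Mazur--Carayol model is smooth away from its supersingular points. We compute the $\delta$-invariant of these points by comparing the genus of the generic fiber with the genera of the Igusa components. Deciding when it vanishes is then a problem in group theory, and its solutions are (a), (b) and (c). If it does not vanish, two supersingular points with trivial stabilizer already force bad reduction. By a theorem of Fr\k{a}czyk--Raimbault \cite{FR19}, such points exist for all but finitely many choices of $\p$ and of the level away from $\p$. For each remaining choice the level at $\p$ can still be arbitrarily deep. We pass to a limit of the level structures and argue according to its $p$-adic Lie algebra.

Section~\ref{section: background} contains background on models of curves and on Shimura curves. In Section~\ref{section: singularities} we compute the supersingular singularities and determine when they are absent. In Section~\ref{section: bad} we prove the criteria for bad reduction and deduce the main theorems. Section~\ref{section: further} records what is left open.

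\section{Background}\label{section: background}

\subsection{Models of curves}

Let $R$ be a complete discrete valuation ring with residue field $\overline{\F}_p$. Let $X$ be a smooth, projective, geometrically connected curve over its fraction field. A \textbf{model} of $X$ will always be normal, projective and flat over $R$, with reduced special fiber. These properties are preserved by finite extensions of $R$ and by quotients by finite groups of $R$-automorphisms. The curve $X$ has \textbf{potentially good reduction} if it has a smooth model over a finite extension of $R$. We use the following standard facts.
\begin{itemize}
\item In a quotient by a finite group, the image of a smooth point is smooth \cite[Proposition~10.3.48]{Liu02}.
\item The quotient of the special fiber maps to the special fiber of the quotient by a universal homeomorphism \cite[A7.2]{KM85}. In particular, the geometric genera of corresponding components agree, as do the numbers of branches at corresponding points.
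\item If $X\to X'$ is a finite morphism and $X$ has potentially good reduction, then so does $X'$ \cite[Corollary~4.10]{LL99}.
\end{itemize}

Let $\cX$ be a model of $X$. For a component $C$ of the special fiber, let $g(C)$ be its geometric genus. For a closed point $x$ of the special fiber, let $\delta_x$ be its $\delta$-invariant and $r_x$ the number of branches through it, and put $g_x\coloneqq\delta_x-r_x+1\geq 0$. Let $\Lambda$ be the bipartite graph whose vertices are the components and the singular points, with one edge for each branch at a singular point. Since the special fiber has arithmetic genus $g(X)$, we have
\begin{equation}\label{eqn: genus}
g(X)=\sum_C g(C)+\sum_x g_x+b_1(\Lambda).
\end{equation}

\begin{lemma}\label{lemma: one term}
If $X$ has potentially good reduction, then $b_1(\Lambda)=0$, and at most one of the numbers $g(C)$ and $g_x$ is non-zero.
\end{lemma}
\begin{proof}
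We may assume $g(X)>0$. After extending $R$, choose a semi-stable model $\cX'$ dominating both $\cX$ and a smooth model \cite{Liu06}. It has a component $C'$ of genus $g(X)$. If $C'$ maps onto a component $C$ of $\cX$, then $g(C)=g(X)$.

Otherwise $C'$ lies in the fiber $E$ over a point $x$. This fiber is connected, and it meets the rest of the special fiber in $r_x$ nodes. Glue $\cX'$ over a neighborhood of $x$ to $\cX\setminus\{x\}$. The special fiber of the result also has arithmetic genus $g(X)$, and comparing it with that of $\cX$ gives $g_x=p_a(E)\geq g(X)$. In both cases, \eqref{eqn: genus} forces all other terms to vanish.
\end{proof}

\subsection{Shimura curves}

For $K\leq B^1(\A_f)$ compact open, $X(K)$ is the quotient of the upper half-plane by $B^1(F)\cap K$, with its cusps added if $B=M_2(\Q)$. By strong approximation, $B^1(F)\cap K$ is dense in $K$. If $X=X(K)$ has genus $g$, has $c(X)$ cusps, and has $e(X)$ elliptic points of orders $m_i$, then
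\[ \chi(X)=2g-2+c(X)+\sum_i\left(1-\frac1{m_i}\right)>0. \]

\begin{theorem}[\cite{FR19}]\label{theorem: FR}
Along any sequence of pairwise non-conjugate congruence lattices in $\PSL_2(\R)$, we have $2g/\chi\to1$.
\end{theorem}

Along such a sequence $\chi\to\infty$, so it follows that $e/\chi\to 0$.

\begin{setup}\label{setup}
Let $\p$ be a prime of $F$ at which $B$ splits, of norm $q$ and residue characteristic $p$. Fix a place of $\overline{\Q}$ above $\p$. Write $L=F_\p$, $\cO=\cO_\p$ and $G=\SL_2(\cO)$, and let $G_n$ be the kernel of $G\to\SL_2(\cO/\p^n)$. Let $K\leq G\times B^1(\A_f^\p)$ be a compact open subgroup containing $-1$, and let $\overline H\leq G$ and $K^\p\leq B^1(\A_f^\p)$ be its two projections. Put
\[ H=K\cap G,\qquad X=X(K),\qquad X^0=X(G\times K^\p). \]
Then $H$ is normal in $\overline H$, and $X\to X^0$ has degree $[G:H]$.
\end{setup}

\subsection{Integral models}

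The following description is due to Katz--Mazur \cite[Chapters 10, 12 and 13]{KM85} for modular curves, and to Carayol \cite[\S\S5--9]{Car86} for Shimura curves; see also \cite{Buz97} for $F=\Q$. For the deformation rings see \cite{Dri74,Str08}, and for the number of supersingular points see \cite{Iha81}.\footnote{Carayol works with the group $B^\times$. By Chevalley's theorem on congruence subgroups of $\cO_F^\times$, the tame level of his curves can be chosen so that $Y_0$ and $Y_n$ below are geometric components of them.}

\begin{theorem}\label{theorem: models}
Fix $n\geq 1$. There are arbitrarily small open normal subgroups $K'\leq K^\p$, with $-1\notin K'$, for which the following holds. The curve $Y_0\coloneqq X(G\times K')$ has genus at least $2$ and no elliptic points. The curve $Y_n\coloneqq X(G_n\times K')$ has a model $\cY_n$, over a finite extension $R$ of the completed maximal unramified extension of $\cO$, on which $G\times K^\p$ acts, and which has these properties.
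\begin{enumerate}
\item The model $\cY_0\coloneqq\cY_n/G$ is smooth. Its special fiber has exactly $(q-1)\chi(Y_0)/2$ supersingular points, and each has a single preimage in $\cY_n$. The model $\cY_n$ is smooth away from these preimages. The cusps, if there are any, specialize to distinct points that are not supersingular.
\item The components of the special fiber of $\cY_n$ are smooth curves $\Ig_z$, indexed $G$-equivariantly by the lines $z\in\P^1(\cO/\p^n)$. Each is stable under $K^\p$. The stabilizer of $z$ in $G$ acts on $\Ig_z$ through its eigenvalue $a\in(\cO/\p^n)^\times$ on $(\cO/\p^n)^2/z$. This action of $(\cO/\p^n)^\times$ is free away from the supersingular points, and the quotient maps to the special fiber of $\cY_0$ by a universal homeomorphism.
\item At each supersingular point, the completed local ring of $\cY_n$, with its $G$-action, is the base change to $R$, over its ring of constants, of Drinfeld's deformation ring of level $\p^n$ for the formal $\cO$-module of height $2$. The value $t$ of the Drinfeld level structure on a generator of $(\cO/\p^n)^2/z$ is a uniformizer of $\Ig_z$, and $a$ acts by $t\mapsto[a](t)$.
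\end{enumerate}
\end{theorem}

We always take $n$ large and $K'$ small enough that $G_n\times K'\leq K$. We then obtain models
\[ \cY_H\coloneqq\cY_n/H,\qquad \cX\coloneqq\cY_n/K,\qquad \cX^0\coloneqq\cY_0/K^\p \]
of $X(H\times K')$, of $X$ and of $X^0$. The group $\Delta\coloneqq K^\p/\pm K'\cong K/\pm(H\times K')$ acts compatibly on $\cY_H$ and on $\cY_0$, with quotients $\cX$ and $\cX^0$. It acts faithfully on the special fiber of $\cY_0$, because $g(Y_0)\geq2$.

Each supersingular point of $\cX^0$ has a single preimage in $\cX$. Consequently, every component of $\cX$ passes through every supersingular point. The components of $\cX$ correspond to the orbits of $\overline H$ on $\P^1(\cO)=\P^1(L)$.

\section{The supersingular singularities}\label{section: singularities}

\subsection{The $\delta$-invariant}

For a non-trivial character $\xi$ of $\cO^\times$ of finite order, let $c(\xi)$ be the least $c\geq 1$ such that $\xi$ is trivial on $1+\p^c$. Put
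\[ w(\xi)\coloneqq\tfrac12(q+1)q^{c(\xi)-1}\quad\text{for }\xi\neq1,\qquad w(1)\coloneqq1. \]

\begin{lemma}\label{lemma: conductor}
Let $\xi$ be a character of $(\cO/\p^n)^\times$, and let $a(\xi)$ be its Artin conductor for the action on $\Ig_z$ at a supersingular point. Then $1+\frac12(q-1)a(\xi)=w(\xi)$.
\end{lemma}

For $\cO=\Z_p$, this is Igusa's computation \cite{Igu68}.

\begin{proof}
Let $\pi$ be a uniformizer of $\cO$, and put $t_j=[\pi^{n-j}](t)$ for $1\leq j\leq n$. These are non-zero elements of $\overline{\F}_p[[t]]$. The level structure vanishes on $z$, so Drinfeld's condition says that $[\pi](T)$ is a unit times $\prod_{b\in\F_q}(T-[b](t_1))^q$.

Substitute $T=t_{j+1}$. The factor with $b=0$ shows that $\ord t_j>\ord t_{j+1}$. Hence $\ord t_{j+1}<\ord t_1$, and the same product then gives $\ord t_j=q^2\ord t_{j+1}$. So if $a-1$ has valuation $i<n$, then
\[ \ord([a](t)-t)=\ord [a-1](t)=q^{2i}. \]
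For $1\leq i<n$, the lower ramification groups with indices $q^{2i-2},\dots,q^{2i}-1$ are therefore equal to the image of $1+\p^i$. For $\xi\neq1$ we obtain
\[ a(\xi)=1+\sum_{i=1}^{c(\xi)-1}\frac{q^{2i}-q^{2i-2}}{(q-1)q^{i-1}}=1+(q+1)\frac{q^{c(\xi)-1}-1}{q-1}. \]
This gives the claim for $\xi\neq 1$, and $a(1)=0$.
\end{proof}

For a closed subgroup $H\leq G$ and a line $z\in\P^1(L)$, let $A_z(H)\leq\cO^\times$ be the group of eigenvalues on $z$ of the elements of $H$ that fix $z$. If $H$ is open, let $r(H)$ be its number of orbits on $\P^1(L)$, and put
\[ \Phi(H)\coloneqq\sum_{z\in H\backslash\P^1(L)}\ \sum_{\xi}w(\xi), \]
where $\xi$ runs over the characters of $\cO^\times/A_z(H)$.

\begin{proposition}\label{prop: delta}
Every supersingular point of $\cY_H$ has $r(H)$ branches, and its $\delta$-invariant is
\[ \delta(H)\coloneqq\frac{[G:H]-\Phi(H)}{q-1}. \]
All other points of $\cY_H$ are smooth.
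\end{proposition}
\begin{proof}
The number of branches and the last assertion follow from parts (1) and (2) of Theorem~\ref{theorem: models}. By part (3), all supersingular points have the same $\delta$-invariant, say $\delta$. Write $\chi=\chi(Y_0)$, so that there are $(q-1)\chi/2$ such points.

Up to universal homeomorphism, the normalization of the component $C_z$ attached to the orbit of $z$ is $\Ig_z/A_z(H)$. This is an abelian cover of $\Ig_z/\cO^\times$, ramified only at the supersingular points. Let $c(C_z)$ be the number of cusps that specialize to $C_z$. The conductor--discriminant formula and Lemma~\ref{lemma: conductor} give
\[ 2g(C_z)-2+c(C_z)=\sum_\xi\left(\chi+\frac{(q-1)\chi}{2}\,a(\xi)\right)=\chi\sum_\xi w(\xi). \]
The generic fiber of $\cY_H$ has $2g-2+c=[G:H]\chi$, and the two fibers have the same arithmetic genus. Hence
\[ [G:H]\chi=\Phi(H)\chi+2\delta\cdot\frac{(q-1)\chi}2.\qedhere \]
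\end{proof}

For example, the preimage of a Borel subgroup of $\SL_2(\F_q)$ has index $q+1$ and $\Phi=2$. We recover the nodes of the Deligne--Rapoport model.

\begin{definition}
An open subgroup $H\leq G$ is \textbf{smooth} if $\Phi(H)=[G:H]$.
\end{definition}

\begin{corollary}\label{cor: smooth}
A smooth subgroup is transitive on $\P^1(L)$, and every subgroup of $G$ that contains it is smooth. In Setup~\ref{setup}, if $H$ is smooth then $X$ has potentially good reduction.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop: delta}, $H$ is smooth if and only if $\cY_H$ is smooth. In that case there is one branch at each point, and all finite quotients of $\cY_H$ are smooth.
\end{proof}

\subsection{Classification of smooth subgroups}

Let $P\leq G$ be the subgroup of upper triangular matrices, and let $U\leq P$ be the unipotent ones. For an open subgroup $H$ that is transitive on $\P^1(L)=G/P$, we write $A(H)$ for $A_z(H)$, where $z$ is the line fixed by $P$. We then have
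\[ [G:H]=[P:P\cap H]=mu,\qquad\text{where } m=[\cO^\times:A(H)]\text{ and }u=[U:U\cap H]. \]

\begin{proposition}\label{prop: classification}
The smooth subgroups that contain $G_1$ are exactly the groups \textnormal{(a)}, \textnormal{(b)} and \textnormal{(c)} of Theorem~\ref{theorem: Shimura}. If $\p^2\nmid2$, then every smooth subgroup contains $G_1$.
\end{proposition}
\begin{proof}
Let $H\geq G_1$ be transitive. Then $u\mid q$ and $m\mid q-1$, and $H$ is smooth if and only if $mu=1+\frac12(q+1)(m-1)$. With $k=(q-1)/m$, this reads
\begin{equation}\label{eqn: level one}
k=q+1-2u.
\end{equation}
If $m=1$, then $u=1$ and $H=G$. Otherwise $1\leq k\leq (q-1)/2$. This gives $q/4<u\leq q/2$, which leaves two cases.
\begin{itemize}
\item If $u=q/2$, then $k=1$ and $q\geq4$, and $H/G_1$ has order $2(q+1)$.
\item If $u=q/3$, then $k=q/3+1$ divides $q-1=3k-4$, so $k\mid 4$. As $m>1$, we get $q=9$, and $H/G_1$ has order $120$.
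\end{itemize}
By Dickson's classification \cite[II.8.27]{Hup67}, $H$ is as in (b) or (c).

Conversely, in (b) the torus is simply transitive on $\P^1(\F_q)$, and a point stabilizer in its normalizer has order $2$. So $(k,u)=(1,q/2)$. In (c), a point stabilizer in $A_5\leq\PSL_2(\F_9)$ lies in a group of order $36$ with cyclic Sylow $2$-subgroup, so it has order at most $6$. Hence $A_5$ is transitive on the $10$ points, with stabilizers of order $6$, and $(k,u)=(4,3)$. In both cases \eqref{eqn: level one} holds.

Now suppose that $\p^2\nmid2$ and that $H$ is smooth but does not contain $G_1$. Then $H_0\coloneqq HG_1$ is smooth, so it is one of the groups just found. Call its invariants $m_0$ and $u_0$; note that $u_0<q$. By Corollary~\ref{cor: smooth} we may assume that $H$ is a maximal subgroup of $H_0$.

Let $M$ be the Frattini subgroup of the pro-$p$ group $G_1$. If $HM=H_0$, then $(H\cap G_1)M=G_1$ and so $H\geq G_1$, which is false. Hence $M\leq H$. By maximality, $V\coloneqq G_1/(H\cap G_1)$ is an irreducible $\F_p[H]$-module. Its order is $v\coloneqq[H_0:H]>1$.

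We claim that $M$ contains the diagonal matrices in $G_2$. If $p$ is odd, then $\mathfrak{sl}_2(\F_q)$ is perfect, so $M\geq G_2$. If $\p=2\cO$, then squaring shows that $M\geq G_3$. Moreover, the commutator of $\left(\begin{smallmatrix}1&2x\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ is congruent to $\operatorname{diag}(1+4x,1-4x)$ modulo $8$. This proves the claim, and so $A(H)\geq1+\p^2$.

Both $H$ and $H_0$ are transitive, so $[P\cap H_0:P\cap H]=v$. Thus $m_1\coloneqq[A(H_0):A(H)]$ is a power of $p$. It follows that $A(H_0)=A(H)(1+\p)$ and that $m_1\leq q$. The $m_0(m_1-1)$ characters that are trivial on $A(H)$ but not on $A(H_0)$ all have $c(\xi)=2$. Subtracting $\Phi(H_0)=[G:H_0]$ from $\Phi(H)=[G:H]$ gives
\[ 2u_0(v-1)=(m_1-1)q(q+1). \]
In particular $m_1>1$. If $p$ is odd, comparing $p$-adic valuations gives $u_0=q$, which is false.

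If $p=2$, it gives $u_0=q/2$, and so $v=m_1+(m_1-1)q$. Since $v$ is a power of $2$, we must have $m_1=q$ and $v=q^2$. Thus $A(H)\cap(1+\p)=1+\p^2$. On the other hand, $-1\in G_1$ is central, and $V$ is irreducible of order greater than $2$, so $-1$ maps to zero in $V$. Hence $-1\in A(H)\cap (1+\p)$. This contradicts $\p^2\nmid2$.
\end{proof}

\begin{example}
Let $F=\Q(\cos(2\pi/7))$, let $B$ be unramified at all finite places, and let $\p=(2)$, so that $q=8$. Choose the level away from $\p$ so that $X^0$ is the Klein quartic. With $H$ as in (b), $X$ is an \'etale cover of $X^0$ of degree $28$ and genus $57$, and it has potentially good reduction at $2$. Up to a Frobenius twist, its special fiber is a cyclic cover of degree $7$ of the reduction of $X^0$, branched at the $14$ supersingular points.
\end{example}

\section{Bad reduction}\label{section: bad}

We keep Setup~\ref{setup}. The goal of this section is the following theorem, in which there is no restriction on the ramification of $\p$.

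\begin{theorem}\label{theorem: general}
There is an absolute constant $\chi_0$ such that, whenever $\chi(X)>\chi_0$, the curve $X$ has potentially good reduction at the chosen place above $\p$ if and only if $\Phi(H)=[G:H]$.
\end{theorem}

\subsection{Many supersingular points}

For a supersingular point $s$ of $\cX^0$, let $\Delta_s\leq\Delta$ be the stabilizer of a point of $\cY_0$ above it. We call $s$ \textbf{free} if $\Delta_s$ is trivial. Theorem~\ref{theorem: models}(1) gives
\begin{equation}\label{eqn: mass}
\sum_s\frac1{\#\Delta_s}=\frac{(q-1)\chi(X^0)}2.
\end{equation}

\begin{lemma}\label{lemma: free}
At most $e(X^0)$ supersingular points of $\cX^0$ are not free. In particular, if $(q-1)\chi(X^0)>e(X^0)+2$, then at least two are free.
\end{lemma}
\begin{proof}
Suppose that $\gamma\neq1$ in $\Delta$ fixes a closed point of $\cY_0$, with completed local ring $R[[t]]$. Then $\gamma(t)-t$ is not a unit, and it is non-zero on the special fiber. By Weierstrass preparation, $\gamma$ fixes a point of the generic fiber that specializes to the given point. So every point that is not free is the specialization of an elliptic point of $X^0$. Such points contribute at most $e(X^0)/2$ to \eqref{eqn: mass}, which gives the second claim.
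\end{proof}

\begin{proposition}\label{prop: two free}
If $H$ is not smooth and $\cX^0$ has two free supersingular points, then $X$ does not have potentially good reduction.
\end{proposition}
\begin{proof}
Let $x_1,x_2\in\cX$ lie above the two free points. The map $\cY_H\to\cX$ is \'etale above $x_1$ and $x_2$. So each of them has $r=r(H)$ branches and $\delta$-invariant $\delta(H)>0$.

If $r=1$, then $g_{x_1}$ and $g_{x_2}$ are both positive. If $r\geq2$, consider the subgraph of $\Lambda$ spanned by $x_1$, $x_2$ and the components. It has $2r$ edges and at most $r+2$ vertices, so it contains a cycle. In both cases Lemma~\ref{lemma: one term} applies.
\end{proof}

\subsection{Deep level at $\p$}

In this subsection $F$, $B$, $\p$ and $K^\p$ are fixed. For an open subgroup $H\leq G$ containing $-1$, we abbreviate $X(H\times K^\p)$ to $X_H$, and we write $\cX_H$ for its model. For a closed subgroup $H\leq G$, we call a line $z$ \textbf{wild} for $H$ if $A_z(H)$ does not contain the open subgroup $(\cO^\times)^{p(q-1)}$.

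\begin{lemma}\label{lemma: wild}
Let $H$ be open and contain $-1$. If $z$ is wild for $H$, then the corresponding component of $\cX_H$ has positive genus.
\end{lemma}
\begin{proof}
The group $(\cO/\p^n)^\times\times K^\p/K'$ acts on $\Ig_z$, with kernel generated by $(-1,-1)$. So $\cO^\times/A_z(H)$ acts faithfully on $\Ig_z/(A_z(H)\times K^\p)$, which has the same genus as our component. The group $\cO^\times/A_z(H)$ has an element of order $p^2$, and $\PGL_2(\overline{\F}_p)$ has none.
\end{proof}

Let $\fg=\mathfrak{sl}_2(L)$, regarded as a Lie algebra over $\Q_p$, and let $\fb_z\subset\fg$ be the stabilizer of the line $z$. We call $\beta\in\fg$ \textbf{elliptic} if $-\det\beta$ is not a square in $L$, that is, if $\beta$ lies in no $\fb_z$. Orthogonality in $\fg$ refers to the pairing $\langle x,y\rangle=\Tr_{L/\Q_p}\tr(xy)$.

\begin{lemma}\label{lemma: Lie}
Let $H_\infty\leq G$ be a closed subgroup of infinite index, with Lie algebra $\fh\subsetneq\fg$. At least one of the following holds.
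\begin{enumerate}
\item There are two lines in different $H_\infty$-orbits that are both wild for $H_\infty$.
\item Every line is wild for $H_\infty$, and some elliptic $\beta\in\fg$ is orthogonal to $\fh$.
\end{enumerate}
\end{lemma}
\begin{proof}
The span $L\fh$ is an $L$-subalgebra of $\fg$. So it is contained in some $\fb_{z_0}$, or it is an elliptic line, or it equals $\fg$.

\emph{The case $\fh\subset\fb_{z_0}$.} Some open normal subgroup $H'\leq H_\infty$, of index $\nu$ say, fixes $z_0$. Let $z\neq z_0$ be congruent to $z_0$ modulo $\p^k$. An element of $H'$ that fixes $z$ has eigenvalues $a$ on $z$ and $a^{-1}$ on $z_0$, and these are congruent modulo $\p^k$. Hence $A_z(H_\infty)^{2\nu}\leq1+\p^k$, and $z$ is wild once $k$ is large. As $H'$ preserves the distance to $z_0$, such lines fall into infinitely many orbits. So (1) holds.

\emph{The case of an elliptic line.} Here $\fh\cap\fb_z=0$ for all $z$. So each $A_z(H_\infty)$ is finite, and each $z$ is wild. On the $L$-plane orthogonal to $L\fh$, the form $-\det$ is a non-degenerate binary form. It represents at least half of the square classes of $L^\times$, of which there are at least four. So this plane contains an elliptic element, and (2) holds.

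\emph{The case $L\fh=\fg$.} We first recall why $\fh$ is a form of $\fg$ over a subfield. Let $\mathcal A\subset\End_L(\fg)$ be the $\Q_p$-algebra generated by $\ad\fh$. By Burnside's theorem it spans $\End_L(\fg)$ over $L$. So it has no non-zero nilpotent ideal, and its center is a subfield $L_0$ of $L$. Thus $\mathcal A$ is central simple over $L_0$, and $\mathcal A\otimes_{L_0}L=\End_L(\fg)$. It follows that $\fh$ is an $L_0$-vector space, and that $4\tr(xy)=\tr(\ad x\ad y)$ lies in $L_0$ for $x,y\in\fh$. Since the trace form is non-degenerate, an $L$-basis of $\fg$ contained in $\fh$ is an $L_0$-basis of $\fh$. In particular $L_0\neq L$.

The eigenvalues $\lambda$ of elements of $\fh\cap\fb_z$ satisfy $\lambda^2\in L_0$, so they do not fill $L$. Thus $A_z(H_\infty)$ is not open, and every line is wild. If $H_\infty$ is not transitive on $\P^1(L)$, then (1) holds.

If it is transitive, then $\dim_{\Q_p}\fh\geq[L:\Q_p]$, so $[L:L_0]\leq3$. At most two square classes of $L_0^\times$ then become trivial in $L$. The ternary form $-\det$ on $\fh$ represents all square classes of $L_0^\times$ with at most one exception, and there are at least four classes. So $\fh$ contains an elliptic element $x$. Choose $\theta\in L^\times$ with $\Tr_{L/L_0}\theta=0$. Then $\beta=\theta x$ is elliptic and orthogonal to $\fh$, and (2) holds.
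\end{proof}

In case (2), we use $\beta$ to find cohomology that does not come from the components of $\cX_H$. The characters $\psi_\beta$ below are the usual ones from the construction of supercuspidal representations (see \cite{BH06}).

\begin{lemma}\label{lemma: cuspidal}
Let $H_\infty\leq G$ be a closed subgroup containing $-1$. Suppose that an elliptic $\beta\in\fg$ is orthogonal to its Lie algebra $\fh$. Then for $H=H_\infty G_n$ with $n$ large, we have
\[ g(X_H)>\sum_Cg(C), \]
where $C$ runs over the components of $\cX_H$.
\end{lemma}
\begin{proof}
Multiplying by a power of $p$, we may assume $\beta\in M_2(\cO)$. Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$. For $j\geq2$, put $G(j)=G\cap(1+p^jM_2(\cO))$. For $\alpha\in\fg\cap M_2(\cO)$, the formula
\[ \psi_\alpha(g)=\psi\bigl(p^{1-2j}\Tr_{L/\Q_p}\tr(\alpha(g-1))\bigr) \]
defines a character of $G(j)$. Evaluating it on unipotent and diagonal matrices, we find a constant $j_0$, depending only on $L$, with two properties:
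\begin{itemize}
\item if $\psi_\alpha$ is trivial on $U\cap G(j)$, then the lower left entry of $\alpha$ lies in $p^{j-j_0}\cO$;
\item if $\psi_\alpha$ is trivial, then $\alpha\in p^{j-j_0}M_2(\cO)$.
\end{itemize}

For $g\in H_\infty\cap G(j)$, we have $\log g\in\fh$ and $g-1\equiv\log g\pmod{p^{2j-1}}$. So $\psi_\beta$ is trivial on $H_\infty\cap G(j)$. Therefore some irreducible constituent $\sigma_j$ of $\operatorname{Ind}_{G(j)}^G\psi_\beta$ has a non-zero $H_\infty$-fixed vector. In particular $\sigma_j(-1)=1$. By Clifford theory, the restriction of $\sigma_j$ to $G(j)$ is a sum, with equal multiplicities, of the characters $\psi_{k\beta k^{-1}}$ for $k\in G$.

Since $\beta$ is elliptic, the lower left entry of $k\beta k^{-1}$ never vanishes. By compactness its valuation is bounded. Hence
\begin{equation}\label{eqn: no U}
\sigma_j^U=0\quad\text{for large }j.
\end{equation}

Next, let $\gamma\in G$ be non-central. It permutes the isotypic subspaces for $G(j)$. So $|\tr\sigma_j(\gamma)|/\dim\sigma_j$ is at most the Haar measure of the set of $k\in G$ such that $\gamma$ commutes with $k\beta k^{-1}$ modulo $p^{j-j_0}$. As $j\to\infty$, these sets decrease to the set of $k$ for which $\gamma$ commutes with $k\beta k^{-1}$. The centralizer of $\gamma$ in $\fg$ is an $L$-line, so this set lies in two cosets of a torus, and it has measure zero. Hence
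\begin{equation}\label{eqn: character}
\tr\sigma_j(\gamma)=o(\dim\sigma_j).
\end{equation}

Let $n$ be so large that $\sigma_j$ is trivial on $G_n$. The curve $Z=X_{\pm G_n}$ is a Galois cover of $X^0$ with group $G/\pm G_n$. By the equivariant Riemann--Hurwitz formula, the multiplicity of $\sigma_j$ in $H^1(Z)$ is
\[ (2g(X^0)-2)\dim\sigma_j+\sum_y\bigl(\dim\sigma_j-\dim\sigma_j^{\Gamma_y}\bigr). \]
Here $y$ runs over the elliptic points and cusps of $X^0$, and $\Gamma_y$ is the stabilizer, in the Fuchsian group of $X^0$, of a point above $y$.

At an elliptic point of order $m$, \eqref{eqn: character} gives $\dim\sigma_j^{\Gamma_y}=(1/m+o(1))\dim\sigma_j$. At a cusp, let $\gamma$ generate $\Gamma_y$, and put $T=\frac1m\sum_{i=1}^m\sigma_j(\gamma^i)$ for any fixed $m$. Then
\[ \dim\sigma_j^{\Gamma_y}\leq\tr(T^*T)=(1/m+o(1))\dim\sigma_j. \]
As $m$ is arbitrary, the left side is $o(\dim\sigma_j)$. The multiplicity is therefore $(\chi(X^0)+o(1))\dim\sigma_j$. Fix $j$ so large that this is positive and that \eqref{eqn: no U} holds.

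Now take cohomology with coefficients in $\overline{\Q}_\ell\cong\C$, where $\ell\neq p$. Let $W$ be the $H^1$ of the normalization of the special fiber of $\cX_{\pm G_n}$. The $H^1$ of the special fiber surjects onto $W$. It also injects into $H^1(Z)$, because the model remains normal over every finite extension of $R$. So $W$ is a $G$-equivariant subquotient of $H^1(Z)$.

By Theorem~\ref{theorem: models}(2), $W$ is induced from a representation of $P$ on which $U$ acts trivially. By \eqref{eqn: no U}, it does not contain $\sigma_j$. Hence
\[ 2g(X_H)=\dim H^1(Z)^H\geq\dim W^H+\dim\sigma_j^H>\dim W^H=2\sum_Cg(C).\qedhere \]
\end{proof}

\begin{proposition}\label{prop: deep}
Let $H_\infty\leq G$ be a closed subgroup of infinite index containing $-1$. For $n$ large, the curve $X_{H_\infty G_n}$ has potentially good reduction at no place above $\p$.
\end{proposition}
\begin{proof}
By compactness, $A_z(H_\infty)=\bigcap_nA_z(H_\infty G_n)$. So a line that is wild for $H_\infty$ is wild for $H_\infty G_n$ when $n$ is large. Likewise, two lines in different $H_\infty$-orbits lie in different $H_\infty G_n$-orbits when $n$ is large.

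In case (1) of Lemma~\ref{lemma: Lie}, Lemma~\ref{lemma: wild} then gives two components of positive genus. In case (2) it gives one, and by Lemma~\ref{lemma: cuspidal} a second term of \eqref{eqn: genus} is non-zero. In both cases Lemma~\ref{lemma: one term} applies. The choice of $n$ did not depend on the place.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{lemma}\label{lemma: limit}
Let $H_i\leq G$ be open subgroups with $[G:H_i]\to\infty$. After passing to a subsequence, there is a closed subgroup $H_\infty$ of infinite index such that, for each $n$, we have $H_iG_n=H_\infty G_n$ for all large $i$.
\end{lemma}
\begin{proof}
A diagonal argument produces $H_\infty$. Suppose that it contains $G_k$ for some $k\geq1$. The pro-$p$ group $G_k$ is finitely generated, so its Frattini subgroup contains some $G_n$. For large $i$ we have $(H_i\cap G_k)G_n=G_k$, and so $H_i\geq G_k$. This contradicts $[G:H_i]\to\infty$.
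\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: general}]
One direction is Corollary~\ref{cor: smooth}. Suppose that the other fails for every $\chi_0$. Then there is a sequence of curves $X_i=X(K_i)$ as in Setup~\ref{setup}, each with potentially good reduction at its chosen place, such that no $H_i$ is smooth and $\chi(X_i)\to\infty$.

By Lemma~\ref{lemma: free} and Proposition~\ref{prop: two free}, we have
\[ (q_i-1)\chi(X_i^0)\leq e(X_i^0)+2. \]
By Theorem~\ref{theorem: FR}, the Fuchsian groups of the $X_i^0$ fall into finitely many conjugacy classes, and then $q_i$ is bounded. The conjugacy class determines $F$, $B$ and $G\times K^\p$ up to isomorphism. So after passing to a subsequence, we may assume that $F$, $B$, $\p$ and $K^\p$ do not depend on $i$. Then $[G:H_i]=\chi(X_i)/\chi(X^0)\to\infty$.

Suppose first that $[G:\overline H_i]$ is unbounded. Apply Lemma~\ref{lemma: limit} to a subsequence of the groups $\overline H_i$, all of which contain $-1$. For each $n$, the curve $X_i$ covers $X_{H_\infty G_n}$ when $i$ is large. So $X_{H_\infty G_n}$ has potentially good reduction at some place above $\p$. This contradicts Proposition~\ref{prop: deep}.

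Otherwise we may assume that $\overline H_i=\overline H$ is constant. Apply Lemma~\ref{lemma: limit} to the $H_i$. The limit $H_\infty$ is normal in the open subgroup $\overline H$, so its Lie algebra is a proper ideal of the simple algebra $\fg$. Hence $H_\infty$ is finite, and so $r(H_i)\to\infty$.

By \eqref{eqn: mass} and Lemma~\ref{lemma: free}, some supersingular point $s$ of $\cX^0$ satisfies
\[ \#\Delta_s\leq\max\{1,\ 2e(X^0)/\chi(X^0)\}. \]
This bound does not depend on $i$. The point above $s$ on the model of $X_i$ has at least $r(H_i)/\#\Delta_s$ branches, while that model has only $r(\overline H)$ components. For large $i$, some component therefore has two branches at this point. So $b_1(\Lambda)>0$, which contradicts Lemma~\ref{lemma: one term}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: Shimura}]
Combine Corollary~\ref{cor: smooth}, Proposition~\ref{prop: classification} and Theorem~\ref{theorem: general}.
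\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: modular}]
Let $K$ be the closure of $\Gamma$ in $\SL_2(\widehat\Z)$. If $p$ divides the level of $\Gamma$, then $H\neq G$. By Proposition~\ref{prop: classification}, $\SL_2(\Z_p)$ has no proper smooth subgroup. So Theorem~\ref{theorem: general} bounds the index of $\Gamma$ in $\SL_2(\Z)$, which proves the finiteness.

For $p\geq5$, there are $\lfloor p/12\rfloor$ supersingular $j$-invariants other than $0$ and $1728$, and every point of $\cX^0$ above one of them is free. Proposition~\ref{prop: two free} therefore rules out $p\geq29$.

Let $p=23$, and suppose that $X$ has potentially good reduction. There are three supersingular $j$-invariants, and $\cX$ has a point $x$ above a free point. If $r(H)\geq2$, then either some component has two branches at $x$, or there are two components, and these meet in at least three points. Both possibilities give a cycle in $\Lambda$. So $H$ is transitive, and $g_x=\delta(H)>0$. By Lemma~\ref{lemma: one term}, the unique component of $\cX$ is rational.

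This component dominates the component of $X(\overline HG_1\times\SL_2(\widehat\Z^p))$. Up to universal homeomorphism, the normalization of the latter is a cyclic cover of the $j$-line that is totally ramified at three points. Its degree $[\Z_{23}^\times:A(\overline HG_1)]$ is $1$ or $11$. As the cover is rational, the degree is $1$. Hence the image of $\overline H$ in $\SL_2(\F_{23})$ has order divisible by $22\cdot24$, so its index divides $23$. By Galois's theorem \cite[II.8.28]{Hup67}, it is the whole group. The image of $H$ is a transitive normal subgroup, so it is also the whole group. Then $H=G$ by \cite[IV.3.4, Lemma 3]{Ser68}, a contradiction.

Finally, let $p=19$, and let $\Gamma$ be the preimage of a subgroup $A_5\leq\PSL_2(\F_{19})$. It has index $57$ and three cusps. It has five elliptic points of order $2$ and three of order $3$. So $X_\Gamma$ has genus $2$. The group $A_5$ is transitive on $\P^1(\F_{19})$, with stabilizers of order $3$. Hence $[\Z_{19}^\times:A(H)]=3$, so that $\Phi(H)=21$ and $\delta(H)=(57-21)/18=2$. The point $x\in\cX$ above the free supersingular $j$-invariant thus has $g_x=2$.

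After an extension of $R$, the model $\cY_1$ is dominated equivariantly by a semi-stable model whose fiber over each supersingular point is a single smooth component \cite{BW04,EP21}. Its quotient by $K$ is a semi-stable model of $X_\Gamma$ whose fiber $E$ over $x$ is a single smooth component. As in the proof of Lemma~\ref{lemma: one term}, $g(E)=g_x=2$. Since this is the genus of $X_\Gamma$, the stable model of $X_\Gamma$ is smooth.
\end{proof}

\section{Further directions}\label{section: further}

The compactness argument in Section~\ref{section: bad} does not give a value for $\chi_0$, and we have not listed the exceptions in Theorem~\ref{theorem: modular}. Proposition~\ref{prop: two free} is explicit, however, and it leaves few possibilities for $p$ and for the level away from $p$.

\begin{question}
What is the largest genus of a modular curve with potentially good reduction at a prime dividing its level?
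\end{question}

The hypothesis $\p^2\nmid2$ enters only through Proposition~\ref{prop: classification}. For odd $p$, deeper smooth subgroups are excluded there by comparing valuations. For $p=2$, the last step relies on $-1\notin1+\p^2$.

\begin{question}
Let $\cO$ be the ring of integers of a ramified extension of $\Q_2$. Which open subgroups $H\leq\SL_2(\cO)$ satisfy $\Phi(H)=[\SL_2(\cO):H]$?
\end{question}

We have not treated the primes at which $B$ ramifies, nor Fuchsian groups that lie outside the image of $B^1(F)$, such as those containing Atkin--Lehner involutions.

\end{document}
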